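\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent{\bf #1}\ }{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\Hi}{{\mathcal H}_\infty^-}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{The exact blow-up rate of the ${\mathcal H}_\infty$ calculus\\ for semigroups on Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ generate a semigroup on a Hilbert space with $\|T(t)\|\le Me^{-\omega t}$, where $M>1$ and $\omega>0$, and let $g$ be bounded and analytic on the left half-plane. The norm of $g(A)T(t)$ is known to be at most of order $\Lambda=\log(1/\omega t)$ for $t\downarrow0$. We show that the exact worst-case order is
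\[
\Lambda\,(1-M^{-2})^{\frac12\log^*\Lambda},
\]
where $\log^*$ is the iterated logarithm. In particular, the norm is always $o(|\log t|)$.

The same formula gives the sharp form of Peller's estimate for polynomials in a power bounded operator. It follows that the polynomial norms belonging to different power bounds are inequivalent, which answers a question of Peller.
\end{abstract}

\section{Introduction}

For the generator of a contraction semigroup on a Hilbert space, von Neumann's inequality gives a bounded ${\mathcal H}_\infty$ calculus. For a general exponentially stable semigroup the operator $g(A)$ can be unbounded, and one may ask how unbounded it can be. Zwart \cite{Zw} proved that $g(A)$ is an admissible output operator and that $\|g(A)T(t)\|=O(t^{-1/2})$. Using the transference principle of \cite{Ha}, Haase and Rozendaal \cite{HR} lowered this to $O(|\log t|)$. Their result is the continuous-time counterpart of Peller's bound $O(\log n)$ for polynomials of degree $n$ in a power bounded operator \cite{Pe}; see also the calculi in \cite{AL,BGT}. In the other direction, Schwenninger \cite{Sc} gave for every $\gamma<1$ an example on a Hilbert space with growth $|\log t|^\gamma$. We close the gap between these results.

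We first fix the notation. Let $A$ generate a strongly continuous semigroup $(T(t))_{t\ge0}$ on a complex Hilbert space $X$, and let $\Hi$ be the algebra of bounded analytic functions on the open left half-plane. For an exponentially stable semigroup and $g\in\Hi$, the bounded operator $g(A):D(A)\to X$ is obtained in \cite{Zw} by applying the Toeplitz operator with symbol $g$ to the trajectories. This calculus is linear and multiplicative. If $g(s)=\int_0^\infty e^{st}h(dt)$, where $h$ is a finite sum of point masses or has a square integrable density, then $g(A)=\int_0^\infty T(t)h(dt)$.

By $\log^*u$ we denote the number of times that $\log$ must be applied to $u$ to reach a number which is at most one. Throughout, $M>1$ is fixed,
\[
\rho=\sqrt{1-M^{-2}},
\]
and $c,C$ denote positive constants which depend only on $M$.

\begin{theorem}\label{main}
For $\omega,t>0$ put $\Lambda=1+\max\{0,\log(1/\omega t)\}$.
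\begin{enumerate}
\item If $\|T(t)\|\le Me^{-\omega t}$ for all $t\ge0$, then for all $g\in\Hi$ and $t>0$
\[
\|g(A)T(t)\|\le C\,\Lambda\,\rho^{\log^*\Lambda}\,\|g\|_\infty .
\]
\item There is a semigroup on a separable Hilbert space with $\|T(t)\|\le Me^{-t}$ such that, with $\omega=1$, for all sufficiently small $t>0$
\[
\sup_{\|g\|_\infty\le1}\|g(A)T(t)\|\ge c\,\Lambda\,\rho^{\log^*\Lambda}.
\]
\end{enumerate}
\end{theorem}

The norm $\|g(A)T(t)\|$ is a sum of contributions from about $\Lambda$ dyadic time scales. In Sections \ref{S2} and \ref{S3} we show that passing from $\ell$ scales to about $\exp\exp\ell$ scales reduces the average contribution by the factor $1-M^{-2}$. In Section \ref{S4} we construct operators for which this is all that is lost. Section \ref{S5} contains the proof of the theorem and its consequences. We do not determine how $c$ and $C$ depend on $M$.

The proof needs some Fourier analysis. For $f\in L^2(\R)$ we write $f(\xi)=\int\check f(t)e^{it\xi}dt$ and call the support of $\check f$ the spectrum, $\spec f$. For bounded functions the spectrum is taken in the sense of distributions. Until Section \ref{S5} we only assume that $\|T(t)\|\le M$. For $f\in L^2$ with compact spectrum in $[0,\infty)$, and for vectors $x,y$ of norm at most one, we put
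\[
f(A)=\int\check f(t)T(t)\,dt,\qquad \phi(f)=\langle f(A)x,y\rangle .
\]
The map $f\mapsto f(A)$ is multiplicative.

Fix a smooth even function $v:\R\to[0,1]$, supported in $(-2,2)$ and equal to one on $[-1,1]$. Let $V_k$ be the convolution operator which multiplies $\check f$ by $v(2^{-k}t)$, and let $\Delta_k=V_k-V_{k-1}$. The $V_k$ are uniformly bounded on $L^1$ and $L^\infty$, and
\begin{equation}\label{comm}
\|V_k(wu)-wV_ku\|_\infty\le C2^{-k}\Lip(w)\|u\|_\infty .
\end{equation}
The kernel of $V_k$ is dominated by $CP_k$, where $P_k(\xi)=\pi^{-1}2^k/(1+4^k\xi^2)$ is the Poisson kernel. For $j\le k$ we have
\begin{equation}\label{poisson}
P_k\le2^{k-j}P_j,\qquad P_j*P_k\le2P_j,\qquad |P_j'|\le2^jP_j .
\end{equation}
We also use the standard Carleson measure estimate \cite[Chapter IV]{St}
\begin{equation}\label{carleson}
P_j*\sum_{k\ge j}|\Delta_kf|^2\le C\|f\|_\infty^2 .
\end{equation}
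To obtain it, average over an interval $I$ of length $2^{-j}$. Plancherel's theorem handles $f1_{3I}$, while the rest of $f$ contributes at most $C2^{j-k}\|f\|_\infty$ to $|\Delta_kf|$ on $I$. Then sum over the translates of $I$.

The estimate for a single scale is the transference argument of \cite{Ha,HR}.

\begin{lemma}\label{single}
For every $k\in\Z$ there is a function $\psi_k$ with $\|\psi_k\|_1\le C$ such that
\[
\phi(f)=\int f\psi_k\qquad\text{whenever }\spec f\subset[2^{k-2},2^{k+2}].
\]
In particular, $\|f(A)\|\le C\|f\|_\infty$ for these $f$. If $\|T(t)\|\le Me^{-\omega t}$, then $C$ may be replaced by $Ce^{-c\omega2^k}$.
\end{lemma}
\begin{proof}
Choose real $\alpha,\beta\in C_c^\infty(0,\infty)$ with $\alpha*\beta=1$ on $[\frac14,4]$, and put
\[
\psi_k(\xi)=\frac1{2\pi}\int(\alpha*\beta)(2^{-k}t)e^{-it\xi}\langle T(t)x,y\rangle\,dt .
\]
The identity is Parseval's formula. Furthermore, $\psi_k(\xi)$ is the inner product of the unitary Fourier transforms of $2^{-k/2}\alpha(2^{-k}t)T(t)x$ and $2^{-k/2}\beta(2^{-k}t)T(t)^*y$, taken at $\xi$ and $-\xi$. The bounds follow from the Cauchy--Schwarz inequality and Plancherel's theorem.
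\end{proof}

\section{Localised trajectories}\label{S2}

In this section we measure the energy of a trajectory at a given time scale, and we localise it in frequency. Fix a real smooth function $a$, supported in $[1,2]$ and symmetric about $\frac32$, with $\|a\|_2=1$. Put $a_k(t)=2^{-k/2}a(2^{-k}t)$ and
\begin{align*}
m_k(x)&=\int a_k(t)^2\|T(t)x\|^2dt,&
\hat x_k(\xi)&=\frac1{\sqrt{2\pi}}\int a_k(t)e^{-it\xi}T(t)x\,dt,\\
m_k^*(y)&=\int a_k(t)^2\|T(t)^*y\|^2dt,&
\hat y_k(\xi)&=\frac1{\sqrt{2\pi}}\int a_k(t)e^{it\xi}T(t)^*y\,dt .
\end{align*}
Then $\int\|\hat x_k\|^2=m_k(x)\le M^2\|x\|^2$. Since the supports of the $a_k$ are ordered, every $x\in X$ satisfies
\begin{equation}\label{mono}
m_{k'}(x)\le M^2m_k(x)\qquad\text{for }k'>k .
\end{equation}
The kernel $J_k(\xi)=\frac1{2\pi}|\int a_k(t)e^{it\xi}dt|^2$ is even, has integral one, and has spectrum in $[-2^k,2^k]$. Moreover, $\|J_k*w-w\|_\infty\le C2^{-k}\Lip(w)$. We let the semigroup act pointwise on $L^2(\R;X)$, where it has the same bound $M$.

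\begin{lemma}\label{local}
Let $w:\R\to[0,1]$ be Lipschitz and let $j\in\Z$.
\begin{enumerate}
\item For $k>j$,
\[
\Big|\int w(\xi)\,m_k(\hat x_j(\xi))\,d\xi-\int w\|\hat x_k\|^2\Big|\le C\big(2^{j-k}+2^{-j}\Lip(w)\big).
\]
The same holds for $m_k^*$ and $y$.
\item Let $\tau=3\cdot2^j$, $\tilde x=e^{i\tau\cdot}\sqrt w\,\hat x_j$ and $\tilde y=\sqrt w\,\hat y_j$. For $F\in L^2$ with compact spectrum in $[0,\infty)$,
\[
\langle F(A)\tilde x,\tilde y\rangle=\phi\big(e^{i\tau\cdot}(J_j*w)F\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ and $Z_0$ be the unitary Fourier transforms on $\R^2$ of
\[
a_j(t)a_k(u)T(t+u)x\quad\text{and}\quad a_j(t)a_k(t+u)T(t+u)x .
\]
Then $\int\|Z(\xi,\eta)\|^2d\eta=m_k(\hat x_j(\xi))$ and $\|Z_0(\xi,\eta)\|^2=J_j(\xi-\eta)\|\hat x_k(\eta)\|^2$. Both functions have $L^2$-norm at most $M$. Since $\|a_k(\cdot+t)-a_k\|_2\le Ct2^{-k}$, they differ by at most $C2^{j-k}$ in $L^2$. Hence the first integral in the statement is within $C2^{j-k}$ of $\int(J_j*w)\|\hat x_k\|^2$, and the first assertion follows. For $y$ use the adjoint semigroup.

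By the symmetry of $a$ we have $\frac1{2\pi}(\int a_j(t)e^{it\xi}dt)^2=e^{i\tau\xi}J_j(\xi)$. Thus
\[
\langle F(A)\hat x_j(\xi),\hat y_j(\xi)\rangle=\phi\big(e^{i\tau(\cdot-\xi)}J_j(\cdot-\xi)F\big).
\]
Now multiply by $e^{i\tau\xi}w(\xi)$ and integrate.
\end{proof}

Next we compare different scales. Let $f\in L^2$ satisfy $\|f\|_\infty\le1$ and $\spec f\subset[-1,\infty)$. For $k\ge1$ the function $f_k=\Delta_kf$ has its spectrum in $[2^{k-1},2^{k+1}]$. Given integers $n\ge8$ and $K\ge1$, we put for $0\le p<K$
\[
I_p=\{pn+1,\dots,(p+1)n\},\qquad G_p=\frac1n\sum_{k\in I_p}f_k\psi_k,\qquad \lambda_p=|V_{pn-2}G_p| .
\]
Both $G_p$ and $\lambda_p$ have $L^1$-norm at most $C$, and by (\ref{comm})
\begin{equation}\label{dom}
\Big|\int wG_p\Big|\le\int|w|\lambda_p+C2^{-pn}\Lip(w).
\end{equation}
The following lemma says that $\lambda_p$ has little correlation with oscillations at earlier scales. Its proof uses Hilbert's matrix in the way familiar from the triangular projection \cite{KP}.

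\begin{lemma}\label{tri}
Let $h_k\in L^2$ satisfy $\|h_k\|_\infty\le1$ and $\spec h_k\subset[2^k,2^{k+2}]$. Put $H_p=\frac1n\sum_{k\in I_p}h_k$ for $0\le p<K$, and $H_p=0$ for $p<0$. Then
\[
\Big|\sum_{p=0}^{K-1}\sum_{d=2}^{2^n}\frac1d\int H_{p-d}\lambda_p\Big|\le CK .
\]
\end{lemma}
\begin{proof}
Choose $w_p$ with $|w_p|\le1$ and $w_pV_{pn-2}G_p=\lambda_p$, and put
\[
U_p=(V_{pn-2}w_p)\,\frac1n\sum_{k\in I_p}f_k .
\]
The sum telescopes, so $\|U_p\|_\infty\le C/n$. Applying Lemma \ref{single} term by term gives $\|U_p(A)\|\le C$ and $\|H_p(A)\|\le C$.

The Toeplitz matrix with entries $1/(p-q)$ for $2\le|p-q|\le2^n$, and zero otherwise, has norm at most $C$, because the sums $\sum_{d=2}^{2^n}d^{-1}\sin d\theta$ are uniformly bounded. As $\phi(H_qU_p)=\langle U_p(A)x,H_q(A)^*y\rangle$, we obtain
\begin{equation}\label{hilbert}
\Big|\sum_{2\le|p-q|\le2^n}\frac{\phi(H_qU_p)}{p-q}\Big|\le CK .
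\end{equation}
If $q\ge p+2$ and $k\in I_q$, then $\spec(h_kU_p)\subset[2^k,2^{k+3}]$. Hence $|\phi(H_qU_p)|\le C\|U_p\|_\infty\le C/n$.

If $q\le p-2$, then $\spec H_q\subset[0,2^{(p-1)n+2}]$, and so $\Lip(H_q)\le C2^{(p-1)n}$ by Bernstein's inequality. From (\ref{comm}) and Lemma \ref{single} we get
\[
\int H_q\lambda_p=\int V_{pn-2}(H_qw_p)\,G_p=\phi(H_qU_p)+O(2^{-n}).
\]
Substituting both estimates in (\ref{hilbert}), and using $\sum_{d=2}^{2^n}1/d\le n$, proves the lemma.
\end{proof}

\section{The gain of a factor $1-M^{-2}$}\label{S3}

Let $\ell\ge2$ be a power of two and put
\begin{equation}\label{param}
L=2^{8\ell},\qquad n=L^2,\qquad K=4^n,\qquad N=nK .
\end{equation}
We divide $\{1,\dots,N\}$ into blocks $B=\{j+1,\dots,j+\ell\}$, where the base $j$ is a multiple of $\ell$. We keep $f$, $f_k$, $I_p$, $G_p$ and $\lambda_p$ as in the previous section. The next lemma confines the sum $\sum_k\phi(f_k)$ to sets of frequencies which are in use for only a small fraction of the scales.

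\begin{lemma}\label{sparse}
There are an integer $R\le2^{-\ell}N$ and functions $S_B:\R\to[0,1]$ with $\Lip(S_B)\le C2^{j-2\ell}$ such that the following holds. Put $S_k=S_B$ for $k\in B$, and $S_k=0$ for $k\notin\{1,\dots,N\}$. Then
\begin{gather}
\frac1R\sum_{r=1}^RS_{k-r}(\xi)\le C2^{-\ell}\qquad\text{for all }k\text{ and }\xi,\label{sp1}\\
\Big|\sum_{k=1}^N\int(1-S_k)f_k\psi_k\Big|\le C2^{-\ell}N .\label{sp2}
\end{gather}
\end{lemma}
\begin{proof}
For a block $B$ with base $j$ define
\[
\sigma_B=P_{j-2\ell}*\sum_{k\in B}|f_k|^2,\qquad e_B=\frac{\sigma_B}{\sigma_B+2^{-5\ell}} .
\]
By (\ref{carleson}) we have $\sigma_B\le C$, and by (\ref{poisson}) we have $\Lip(e_B)\le2^{j-2\ell}$. For $k\in B$ the identity $f_k=V_{k+1}f_k$ gives $|f_k|^2\le CP_{k+1}*|f_k|^2\le C2^{3\ell}\sigma_B$. Therefore
\begin{equation}\label{inactive}
(1-e_B)|f_k|\le C2^{-\ell}.
\end{equation}
Write $\sigma_k=\sigma_B$ and $e_k=e_B$ for $k\in B$. Let $\bar\sigma_p$ and $\bar e_p$ be their averages over $k\in I_p$, taken to be zero for $p<0$.

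We first show that $\bar\sigma_q$ is small on average against the later $\lambda_p$. Divide each $I_p$ into $L$ intervals $W=\{m+1,\dots,m+L\}$, and consider $\Sigma=\sum_{k\in W}\sigma_k$. This is a real function in $L^2$, bounded by $CL$, with spectrum in $[-2^{m+L+1},2^{m+L+1}]$. Thus
\[
\Sigma=V_{m+1}\Sigma+\sum_{k\in W}\Delta_{k+1}\Sigma .
\]
We have $|V_{m+1}\Sigma|\le CP_m*\Sigma\le C\ell$. Indeed, the first two blocks in $W$ contribute at most $C\ell$. For the other blocks $P_m*P_{j-2\ell}\le2P_m$, and (\ref{carleson}) applies. Taking the part with positive spectrum, we can write $\Delta_{k+1}\Sigma=C_1L\,\mathrm{Re}\,h_k$, with $h_k$ as in Lemma \ref{tri} and a fixed constant $C_1$. Hence
\[
\bar\sigma_p\le C\ell/L+C_1L\,\mathrm{Re}\,H_p .
\]
By Lemma \ref{tri}, the non-negative numbers $E_d=\sum_{p=0}^{K-1}\int\bar\sigma_{p-d}\lambda_p$ satisfy
\[
\sum_{s=n}^{2^n}\frac1{s^2}\sum_{d=2}^sE_d\le2\sum_{d=2}^{2^n}\frac{E_d}d\le C\ell Kn/L+CLK\le C\ell LK .
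\]
Since $\sum_{s=n}^{2^n}1/s\ge n/4$, there is an integer $s\in[n,2^n]$ with
\begin{equation}\label{goods}
\frac1s\sum_{d=2}^sE_d\le C\ell K/L .
\end{equation}

Now we put $R=ns$ and
\[
\chi_p=\max\Big\{0,\;1-\frac{2^\ell}s\sum_{d=2}^s\bar e_{p-d}\Big\},\qquad S_B=e_B\chi_p\quad\text{for }B\subset I_p .
\]
Then $R\le2^{-n}N$ and $\Lip(\chi_p)\le2^{(p-1)n}$. The latter gives the required Lipschitz bound for $S_B$.

Fix $\xi$ and at most $s$ consecutive values of $p$. If $\chi_p(\xi)$ does not vanish for all of them, consider the last one for which it is positive. The definition of that $\chi_p$ shows that the sum of $\bar e_p(\xi)\chi_p(\xi)$ over these values is at most $2^{-\ell}s+2$. An interval of $R$ integers meets at most $s+1$ of the $I_p$, and $s\ge2^\ell$. This proves (\ref{sp1}).

For (\ref{sp2}) write $1-S_B=\chi_p(1-e_B)+(1-\chi_p)$. The first part is covered by (\ref{inactive}). The second part contributes $n\sum_p\int(1-\chi_p)G_p$. Using (\ref{dom}), the inequality $\bar e_q\le2^{5\ell}\bar\sigma_q$, and (\ref{goods}), we bound its modulus by
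\[
n\,\frac{2^{6\ell}}s\sum_{d=2}^sE_d+C2^{-n}N\le C\ell2^{-2\ell}N+C2^{-n}N\le C2^{-\ell}N .
\]
\end{proof}

To iterate without losing a constant at each step, we measure the vectors by their energies.

\begin{definition}\label{valid}
A triple $(\ell,\Theta,\eta)$ is called valid if
\[
\Big|\sum_{k=j+1}^{j+\ell}\langle(\Delta_kf)(A)x,y\rangle\Big|
\le\Theta\sum_{k=j+1}^{j+\ell}\big(m_k(x)+m_k^*(y)\big)+\eta\ell\big(\|x\|^2+\|y\|^2\big)
\]
for every Hilbert space semigroup bounded by $M$, all vectors $x,y$, all $j\in\Z$, and all $f\in L^2$ with $\|f\|_\infty\le1$ and $\spec f\subset[-2^j,\infty)$.
\end{definition}

\begin{lemma}\label{gain}
Let $\ell$ and $N$ be as in (\ref{param}). If $(\ell,\Theta,\eta)$ is valid, then so is
\[
\big(N,\;\rho^2\Theta+M^2\eta,\;C2^{-\ell}(1+\Theta)\big).
\]
\end{lemma}
\begin{proof}
By rescaling time and the vectors, it suffices to estimate $\sum_{k=1}^N\phi(f_k)$ when $\spec f\subset[-1,\infty)$ and $\|x\|^2+\|y\|^2=1$. Take $S_B$ and $R$ from Lemma \ref{sparse}. For a block $B$ with base $j\ge3\ell$ put $\tau=3\cdot2^{j-\ell}$ and
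\[
x_B=e^{i\tau\cdot}\sqrt{S_B}\,\hat x_{j-\ell},\qquad y_B=\sqrt{S_B}\,\hat y_{j-\ell},\qquad F_B=\sum_{k\in B}\Delta_k(e^{-i\tau\cdot}f).
\]
For $k\in B$, the function $(J_{j-\ell}*S_B)\,e^{i\tau\cdot}\Delta_k(e^{-i\tau\cdot}f)$ has its spectrum in $[2^{k-2},2^{k+2}]$. By (\ref{comm}) it is uniformly within $C2^{-\ell}$ of $S_Bf_k$. The first three blocks contribute at most $C\ell$. Thus Lemma \ref{single}, the second part of Lemma \ref{local}, and (\ref{sp2}) give
\begin{equation}\label{reduce}
\Big|\sum_{k=1}^N\phi(f_k)\Big|\le\sum_B|\langle F_B(A)x_B,y_B\rangle|+C2^{-\ell}N .
\end{equation}
Here and below $B$ runs over the blocks with base $j\ge3\ell$. Since $\spec(e^{-i\tau\cdot}f)\subset[-2^j,\infty)$, we may apply the hypothesis to each term, on the space $L^2(\R;X)$. It remains to estimate the energies and the norms of $x_B$; those of $y_B$ are treated in the same way.

Let $k\in B$ and $1\le r\le R$. Applying (\ref{mono}) to the vectors $\hat x_{j-\ell}(\xi)$, and then the first part of Lemma \ref{local}, we find
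\begin{align*}
m_k(x_B)&=\int m_k(\hat x_{j-\ell})-\int(1-S_B)\,m_k(\hat x_{j-\ell})\\
&\le\int m_k(\hat x_{j-\ell})-M^{-2}\int(1-S_B)\,m_{k+r}(\hat x_{j-\ell})\\
&\le m_k(x)-M^{-2}m_{k+r}(x)+M^{-2}\int S_k\|\hat x_{k+r}\|^2+C2^{-\ell}.
\end{align*}
We sum over $k$ and average over $r$. The shift of the index in the second term costs at most $C(R+\ell)$. By (\ref{sp1}) the third terms add up to at most $C2^{-\ell}N$. Hence
\[
\sum_B\sum_{k\in B}m_k(x_B)\le\rho^2\sum_{k=1}^Nm_k(x)+C2^{-\ell}N .
\]
Finally, (\ref{mono}) gives $\ell\|x_B\|^2\le\ell\,m_{j-\ell}(x)\le M^2\sum_{k=j-3\ell+1}^{j-2\ell}m_k(x)$. So $\ell\sum_B\|x_B\|^2\le M^2\sum_{k=1}^Nm_k(x)$. Inserting these estimates in (\ref{reduce}) completes the proof.
\end{proof}

\begin{corollary}\label{upper}
There are integers $2=\ell_0<\ell_1<\cdots$ with $\log^*\ell_i\le2i+C$ such that
\[
\Big\|\sum_{k=j+1}^{j+\ell_i}(\Delta_kf)(A)\Big\|\le C\rho^{2i}\ell_i\|f\|_\infty
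\]
for all $i$ and $j$, and all bounded $f\in L^2$ with spectrum in $[0,\infty)$.
\end{corollary}
\begin{proof}
By Lemma \ref{single} the triple $(2,0,C)$ is valid. Lemma \ref{gain} produces valid triples $(\ell_i,\Theta_i,\eta_i)$. Since $20\ell_{i+1}\le\exp\exp(20\ell_i)$, the bound for $\log^*\ell_i$ holds.

At step $i$ the quantity $1+\Theta_i+M^2\eta_i$ grows at most by the factor $1+C2^{-\ell_i}$, so it is bounded. Hence $\eta_{i+1}\le C2^{-\ell_i}$, and $\sum_i\rho^{-2i}\eta_i<\infty$. The recursion $\Theta_{i+1}=\rho^2\Theta_i+M^2\eta_i$ now gives $\Theta_i+\eta_i\le C\rho^{2i}$.
\end{proof}

\section{A class of power bounded operators}\label{S4}

In this section we show that the gain in Lemma \ref{gain} cannot be improved. The auxiliary notation is independent of that in the previous sections. As with Riesz products, we first replace widely separated scales by independent variables.

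The level of $t\in\Z^n$ is the largest $k$ with $t_k\ne0$, and the level of $0$ is zero. Let $\Gamma^+$ consist of $0$ and all $t$ whose last non-zero coordinate is positive. This is a semigroup, in which the level of a sum is the maximum of the levels. Let $\cA$ be the span of the monomials $z^t$, $t\in\Gamma^+$, on the torus $\mathbb T^n$. The projection $\Pi_k$ on $\cA$ keeps the monomials of level at most $k$. For $p\in\cA$ we denote by $p^{[k]}(z_1,\dots,z_{k-1})$ the coefficient of $z_k$ in $\Pi_kp$. We call a Hilbertian seminorm on $\cA$ {\em split} if
\[
\|p\|^2=|\Pi_0p|^2+\|p-\Pi_0p\|^2 .
\]
Densities on tori are taken with respect to normalised Haar measure. We use the probability densities
\begin{equation}\label{kappa}
\kappa_R(\theta)=\binom{2R}R^{-1}|1+e^{i\theta}|^{2R}\le(2R+1)e^{-R\theta^2/4},\qquad|\theta|\le\pi .
\end{equation}

\begin{definition}\label{model}
A model of size $\ell$ and value $\mathfrak a$ consists of the following data.
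\begin{itemize}
\item A split seminorm on $\cA$ and finite positive measures $\nu_k$ on $\mathbb T^{k-1}$, $1\le k\le n$, such that for all $f\in\cA$ and all $t\in\Gamma^+$ of level $k\ge1$
\begin{equation}\label{defect}
\|z^tf\|^2+\int|\Pi_{k-1}f|^2d\nu_k\le M^2\|f\|^2 .
\end{equation}
\item Positive integers $R_k$ with $\prod_k(4R_k)\le2^\ell$.
\item A polynomial $p\in\cA$ with $\Pi_0p=0$ and $\|p\|_\infty\le1$, of degree at most $R_k$ in $z_k^{\pm1}$, such that for $\kappa=\kappa_{R_1}\otimes\dots\otimes\kappa_{R_n}$
\[
\Big|\sum_k\int(\kappa*p)^{[k]}\,d\nu_k\Big|\ge\mathfrak a .
\]
\end{itemize}
\end{definition}

A model gives rise to an operator. The construction uses a triangular form in the spirit of Foguel's example \cite{Fo}, followed by an induced representation.

\begin{lemma}\label{operator}
Given a model, there are an operator $W$ on a separable Hilbert space with $\sup_m\|W^m\|\le M$, and a polynomial $Q$ of degree at most $2^\ell$, such that $Q(0)=0$, $|Q|\le1$ on the unit disc, and $\|Q(W)\|\ge\mathfrak a/M$.
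\end{lemma}
\begin{proof}
Let $H$ be the Hilbert space defined by the seminorm, and let $H'$ be its space of bounded linear functionals. If $t=(t',1,0,\dots,0)$ has level $k$, put
\[
c_t(f,h)=M^{-1}\int z^{t'}\,\Pi_{k-1}f\;\Pi_{k-1}h\;d\nu_k .
\]
For all other $t\in\Gamma^+$ put $c_t=0$. Then
\[
c_{s+t}(f,h)=c_t(f,z^sh)+c_s(z^tf,h).
\]
Indeed, if $s$ has the higher level, the first term on the right vanishes and the second equals the left-hand side. The opposite case is symmetric. If the levels agree, all three terms vanish. Therefore
\[
\pi(t)(f,\varphi)=\big(z^tf,\ \varphi(z^t\,\cdot)+c_t(f,\cdot)\big)
\]
defines a representation of $\Gamma^+$ on $H\oplus H'$.

Let $t$ have level $k\ge1$, and let $d_f$ be the norm of $\Pi_{k-1}f$ in $L^2(\nu_k)$. The pairing of $\pi(t)(f,\varphi)$ with $(\varphi',h)\in H'\oplus H$ is bounded by
\[
\|z^tf\|\,\|\varphi'\|+d_f\,\frac{d_h}M+M\|\varphi\|\,\frac{\|z^th\|}M .
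\]
By the Cauchy--Schwarz inequality and (\ref{defect}), this is at most $M\|(f,\varphi)\|\,\|(\varphi',h)\|$. So $\|\pi(t)\|\le M$. Moreover, there are unit vectors $x,y$ with $\langle\pi(t)x,y\rangle=c_t(1,1)$ for all $t$.

Put $B_k=\prod_{i<k}(4R_i)$. Expand each integer $r\ge0$ as $r=\sum_kd_k(r)B_k$, where $0\le d_k(r)<4R_k$ for $k<n$. The digit vector satisfies $d(r+m)-d(r)\in\Gamma^+$ for $m\ge0$. On $\ell^2(\mathbb N_0)\otimes(H\oplus H')$ we define $W$ by
\[
W^m(e_r\otimes u)=e_{r+m}\otimes\pi\big(d(r+m)-d(r)\big)u .
\]
These are indeed the powers of one operator, and $\|W^m\|\le M$.

Let $w\in\ell^2(\mathbb N_0)$ be the unit vector proportional to $\prod_k\binom{R_k}{d_k(r)-R_k}$. On its support $R_k\le d_k(r)\le2R_k$. So if $t\in\Gamma^+$ with $|t_k|\le R_k$, and $m=\sum_kt_kB_k$, then $d(r+m)=d(r)+t$ on this support. It follows that
\[
\langle W^m(w\otimes x),w\otimes y\rangle=c_t(1,1)\prod_k\hat\kappa_{R_k}(t_k).
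\]
For $t\ne0$ we have $0<m\le2^\ell$. Hence $Q(z)=p(z^{B_1},\dots,z^{B_n})$ has the required properties.
\end{proof}

To build models we need a seminorm which controls all truncations in $L^2(\mu)$, for product measures $\mu$ whose factors are close to Haar measure. Divide the variables into $K$ consecutive groups. The rank $\rk t$ is the index of the last group on which $t$ does not vanish, with $\rk0=0$. The projection $\Pi_{(m)}$ keeps the monomials of rank at most $m$.

The proof below uses an operator-valued version of Pisier's $M_d$ norms. The idea of turning their summability into a bounded representation is also his, see \cite{Pi1,Pi2}.

\begin{lemma}\label{carrier}
Let $u_j$ be a probability density in the $j$-th group of variables with $\|u_j-1\|_2\le\delta$, and let $\mu=u_1\otimes\dots\otimes u_K$. Suppose that $0<\varepsilon\le1$ and $\delta\log^2(2K)\le c_0\varepsilon^5$, where $c_0$ is a small absolute constant. Then there is a split seminorm on $\cA$ such that
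\[
\|z^tf\|\le(1+\varepsilon)\|f\|,\qquad\|\Pi_{(m)}f\|_{L^2(\mu)}\le(1+\varepsilon)\|f\|
\]
for all $t\in\Gamma^+$ and $0\le m\le K$.
\end{lemma}
\begin{proof}
Let $\E_m$ be the conditional expectation on $L^2(\mu)$ with respect to the first $m$ groups, and put $\mu_m=u_1\otimes\dots\otimes u_m$. We consider arrays $F(m;t_d,\dots,t_1;l)$ of operators on $L^2(\mu)$, where $0\le l,m\le K$ and $t_1,\dots,t_d\in\Gamma^+$. Let $[F]$ be the infimum of the product of the supremum norms of the factors, over all factorisations
\[
F=r(m)\sigma_d(t_d)\cdots\sigma_1(t_1)\iota(l)
\]
through Hilbert spaces. Taking direct sums shows that $[\,\cdot\,]$ is subadditive. Decomposing $\{0,\dots,m\}$ into dyadic intervals gives $1_{l\le m}=\langle\xi_l,\eta_m\rangle$ with $\|\xi_l\|,\|\eta_m\|\le\sqrt\lambda$, where $\lambda=O(\log2K)$. So multiplication by $1_{l\le m}$ increases $[F]$ by at most the factor $\lambda$.

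With $t=t_1+\dots+t_d$, we define
\[
F_d(m;t_d,\dots,t_1;l)=1_{l\le m}\,1_{\rk t\le m}\,z^t\,\E_l .
\]
For $1\le a\le b\le d$ we define the array $F_{d,a,b}$ to be zero unless $t_a$, $t_b$ and $t_a+\dots+t_b$ have the same rank $j\ge1$. In that case we let it be
\[
F_{d-b}(j-1;t_{b+1},\dots,t_d;m)^\top\;\E_{j-1}z^{t_a+\dots+t_b}\;F_{a-1}(j-1;t_{a-1},\dots,t_1;l),
\]
where the transpose refers to the form $\int fh\,d\mu$. Put $D_d=\sum_{a\le b}F_{d,a,b}$. Then
\begin{equation}\label{ident}
F_d=\E_mz^t\E_l-D_d\qquad\text{for }l\le m .
\end{equation}
Indeed, a non-zero term of $D_d$ requires that $j=\rk t>m$, and that $a$ and $b$ are the first and last indices of rank $j$. For these indices the term equals $\E_mz^t\E_l$.

We claim that
\begin{equation}\label{small}
[F_{d,a,b}]\le\delta\,[F_{a-1}]\,[F_{d-b}].
\end{equation}
Take factorisations of $F_{a-1}$ and of the transposed array $F_{d-b}^\top$. Denote the left factor of the first by $r$, and the right factor of the second by $\iota'$. For $a<b$ we join them through $\bigoplus_jL^2(\mu_{j-1}\otimes\mathrm{Haar}_j)$ as follows.
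\begin{itemize}
\item The letter $t_a$, of rank $j$, maps a vector $h$ to $z^{t_a}\E_{j-1}r(j-1)h$ in the $j$-th summand.
\item An intermediate letter $s$ multiplies the summands with $j\ge\rk s$ by $z^s$, and annihilates the others.
\item The letter $t_b$, of rank $j$, takes the $j$-th summand $h$ and maps it to $\iota'(j-1)\int z^{t_b}h\,(u_j-1)\,d\mathrm{Haar}_j$.
\end{itemize}
A letter $t_a$ or $t_b$ of rank zero acts as zero. A monomial of rank $j$ has Haar mean zero in the $j$-th group, so $u_j-1$ may be replaced by $u_j$. Thus we have factorised $F_{d,a,b}$, and the integration against $u_j-1$ has norm at most $\delta$. For $a=b$ we merge the first and last maps. This proves (\ref{small}).

Let $\theta=(1+\varepsilon/2)^{-1}$ and $\Sigma_q=\sum_{d\le q}[F_d]\theta^d$, with $\Sigma_{-1}=0$. The array $\E_mz^t\E_l$ has norm at most one. So (\ref{ident}) and (\ref{small}) give
\[
\Sigma_q\le\frac\lambda{1-\theta}\big(1+\delta\,\Sigma_{q-1}^2\big).
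\]
For small $c_0$ we have $4\delta\lambda^2\le(1-\theta)^2$, and by induction $\Sigma_q\le2\lambda/(1-\theta)$. Consequently,
\[
\zeta:=\sum_{d\ge1}[D_d]\theta^d\le\frac{4\delta\lambda^2}{(1-\theta)^3}=O(c_0\varepsilon^2).
\]

Factorise $D_d$ with middle factors $\sigma_{d,i}(s):H_{d,i-1}\to H_{d,i}$ of norm at most $1/\theta$, and with end factors $r_d,\iota_d$ whose squared norms are at most $2\theta^d[D_d]$. On $L^2(\mu)\oplus\bigoplus_{d\ge1}\bigoplus_{i=0}^dH_{d,i}$ let $\sigma(s)$ act as $z^s$ on $L^2(\mu)$, as $\sigma_{d,i}(s)$ on $H_{d,i-1}$, and as zero on $H_{d,d}$. Let $x_0=1\oplus\bigoplus_d\iota_d(0)1$. Let $\tilde r(m)$ be $\E_m$ on $L^2(\mu)$, $-r_d(m)$ on $H_{d,d}$, and zero on the other summands. Then $\|\sigma(s)\|\le1/\theta$, and both $\|x_0\|^2$ and $\|\tilde r(m)\|^2$ are at most $1+2\zeta$. By (\ref{ident}) with $l=0$,
\[
\tilde r(m)\sigma(t_d)\cdots\sigma(t_1)x_0=\Pi_{(m)}z^{t_1+\dots+t_d}\qquad\text{for all }d\ge0 .
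\]
Write $f\in\cA$ in all possible ways as a finite linear combination of products $z^{t_d}\cdots z^{t_1}$. Let $\|f\|_*$ be the infimum of the norms of the corresponding combinations of the vectors $\sigma(t_d)\cdots\sigma(t_1)x_0$. This is a quotient of a Hilbertian seminorm, hence Hilbertian, and
\[
\|z^tf\|_*\le\theta^{-1}\|f\|_*,\qquad\|1\|_*^2\le1+2\zeta,\qquad\|\Pi_{(m)}f\|_{L^2(\mu)}^2\le(1+2\zeta)\|f\|_*^2 .
\]
For $m=0$ the last inequality shows that the squared distance from $1$ to $\ker\Pi_0$ is at least $(1+2\zeta)^{-1}$. Hence $|\langle1,f\rangle_*|^2\le4\zeta\|f\|_*^2$ for $f\in\ker\Pi_0$. So the split seminorm given by $\|f\|^2=|\Pi_0f|^2+\|f-\Pi_0f\|_*^2$ equals $\|f\|_*$ up to a factor $1+O(\sqrt\zeta)$. For small $c_0$ it has the stated properties.
\end{proof}

We can now combine doubly exponentially many copies of a model. We use Hoeffding's inequality \cite{Ho}: the average of $J$ independent random variables with values in an interval of length $D$ exceeds its mean by $u$ with probability at most $e^{-2Ju^2/D^2}$.

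\begin{lemma}\label{stack}
Suppose that there is a model of size $\ell$ and value $\mathfrak a$, where $\ell$ is sufficiently large in terms of $M$. Let $\varepsilon=1/\log\ell$, and let $K$ be an integer with $1\le K\le\exp\exp(\ell^{1/9})$. Then there is a model of size $(1+\varepsilon)K\ell$ and value $\rho^2(1-C\varepsilon)K\mathfrak a$.
\end{lemma}
\begin{proof}
Put $J=\lfloor\ell^{1/4}\rfloor$, $R=2^J$ and $\beta=J^{-1/4}$. For $\zeta=(e^{i\theta_1},\dots,e^{i\theta_J})$ we define
\[
v=\prod_{j=1}^J(1+\beta\cos\theta_j),\qquad s=\frac1J\sum_{j=1}^J\cos\theta_j,\qquad E=\{s>\beta/10\},\qquad u=\frac{1_{E^c}}{1-|E|},
\]
where $|E|$ is the Haar measure of $E$. The mean of $s$ is zero for Haar measure and $\beta/2$ for $v$. Thus $|E|$ and the $v$-measure of $\{s<2\beta/5\}$ are both at most $e^{-\sqrt J/200}$. In particular, $\|u-1\|_2^2\le2e^{-\sqrt J/200}$.

The trigonometric polynomial
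\[
q=\sum_{i\ge R(1/2+\beta/8)}\binom Ri\Big(\frac{1+s}2\Big)^i\Big(\frac{1-s}2\Big)^{R-i}
\]
has degree at most $R$ in each variable and takes its values in $[0,1]$. It is within $e^{-R\beta^2/800}$ of zero where $s\le\beta/5$, and of one where $s\ge3\beta/10$. Let $\tilde q=\kappa_R^{\otimes J}*q$. By (\ref{kappa}), the probability that this convolution moves some angle by more than $\beta/10$ is at most $J(2R+1)e^{-R\beta^2/400}$. For large $\ell$ it follows that
\begin{equation}\label{qest}
\int\tilde q\,u\le e^{-\sqrt R}\le\varepsilon/K,\qquad\int\tilde q\,v\ge1-\varepsilon .
\end{equation}

The seminorm is constructed in two steps. Put $\gamma=1+\varepsilon$ and $\alpha^2=\gamma^{-2}-M^{-2}$. For large $\ell$ we have $\gamma<M$.

First we place the variables $\zeta$ before the variables $z$ of the given model. Since $\beta\log^2(2J)\le c_0\varepsilon^5$, Lemma \ref{carrier} applies to $v$, with one variable in each group. It gives a seminorm $\|\cdot\|_v$. For $f(\zeta,z)$ we put $f_0=\Pi_Jf$ and
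\[
\|f\|_1^2=\|f_0\|_v^2+\gamma^{-2}\int\|f(\zeta,\cdot)-f_0(\zeta)\|^2\,v(\zeta)\,d\zeta .
\]
This seminorm is split. We attach the zero measure to the variables $\zeta_j$, and $\gamma^{-2}v\otimes\nu_k$ to $z_k$. For $t$ of level at most $J$, inequality (\ref{defect}) holds since $\gamma\le M$. For $t$ of higher level, multiplication by the monomial leaves no part of level at most $J$. By (\ref{defect}) for the given model, the left-hand side is then at most
\[
\frac{M^2}{\gamma^2}\int\|f(\zeta,\cdot)\|^2v\,d\zeta=\frac{M^2}{\gamma^2}\int\big(|f_0|^2+\|f(\zeta,\cdot)-f_0(\zeta)\|^2\big)v\,d\zeta\le M^2\|f\|_1^2 .
\]

Next we take $K$ consecutive groups $(\zeta^{(m)},z^{(m)})$ of these variables. We give each group the density $u(\zeta^{(m)})$, and let $\mu_m$ be the product of the first $m$ densities. Since $\sqrt J$ is of order $\ell^{1/8}$ and $\log K\le\exp(\ell^{1/9})$, Lemma \ref{carrier} applies again. It gives a seminorm $\|\cdot\|_u$. We define the split seminorm
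\[
\|f\|_2^2=\|f\|_u^2+\alpha^2\sum_{m=1}^KN_m(f),\qquad N_m(f)=\int\|\Pi_{(m)}f-\Pi_{(m-1)}f\|_1^2\,d\mu_{m-1},
\]
where $\|\cdot\|_1$ acts in the $m$-th group. To a variable of the $m$-th group we attach the product of $\alpha^2\mu_{m-1}$ and its measure from the first step.

Let $t$ have rank $m\ge1$. Multiplication by the corresponding monomial makes $N_{m'}$ zero for $m'<m$, and leaves it unchanged for $m'>m$. By the first step, the new term $\alpha^2N_m$ and the integral in (\ref{defect}) together are at most
\[
\alpha^2M^2\int\|\Pi_{(m)}f\|_1^2\,d\mu_{m-1}\le\alpha^2M^2\big(\gamma^2\|f\|_u^2+N_m(f)\big).
\]
The term $\|f\|_u^2$ grows by at most the factor $\gamma^2$. Since $\gamma^2(1+\alpha^2M^2)=M^2$, inequality (\ref{defect}) holds for $\|\cdot\|_2$.

As the new polynomial we take
\[
p'=\sum_{m=1}^Kp(z^{(m)})\,q(\zeta^{(m)})\prod_{m'<m}\big(1-q(\zeta^{(m')})\big).
\]
Since $\Pi_0p=0$, we have $p'\in\cA$ and $\Pi_0p'=0$. Since $0\le q\le1$, we have $\|p'\|_\infty\le1$. We use the degree bound $R$ for the variables $\zeta$, and the old bounds $R_k$ for the variables $z$. The size is then at most $K(\ell+J(J+2))\le(1+\varepsilon)K\ell$.

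Only the $m$-th term of $p'$ contributes at the variables $z^{(m)}$. Hence the sum which defines the value gets multiplied by
\[
\alpha^2\gamma^{-2}\Big(\int\tilde q\,v\Big)\sum_{m=1}^K\Big(1-\int\tilde q\,u\Big)^{m-1}.
\]
By (\ref{qest}) this is at least $\rho^2(1-C\varepsilon)K$.
\end{proof}

\begin{corollary}\label{lower}
For every sufficiently large integer $N$ there are an operator $W_N$ on a separable Hilbert space with $\sup_m\|W_N^m\|\le M$, and a polynomial $Q_N$ of degree at most $2^N$, such that $Q_N(0)=0$, $|Q_N|\le1$ on the unit disc, and
\[
\|Q_N(W_N)\|\ge cN\rho^{\log^*N}.
\]
\end{corollary}
\begin{proof}
Fix a large integer $\ell_0$. The data $n=1$, $\|f\|=|\Pi_0f|$, $\nu_1=1$, $p=z_1$ and $R_1=2^{\ell_0-2}$ form a model of size $\ell_0$ and value $\frac12$. We apply Lemma \ref{stack} repeatedly, with $K_i=\lfloor\exp\exp(\ell_i^{1/9})\rfloor$. Since $\sum_i1/\log\ell_i<\infty$, we obtain models of size $\ell_i$ and value $c\rho^{2i}\ell_i$. Furthermore, $\ell_{i+1}^{1/10}\ge\exp\exp(\ell_i^{1/10})$, and so $\log^*\ell_i\ge2i$.

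If $2\ell_i\le N<2\ell_{i+1}$, we apply Lemma \ref{stack} to the $i$-th model with
\[
K=\min\{K_i,\lfloor N/(2\ell_i)\rfloor\}\ge N/(4\ell_i).
\]
This gives a model of size at most $N$ and value $cN\rho^{2i}\ge cN\rho^{\log^*N}$. Now use Lemma \ref{operator}.
\end{proof}

\section{${\mathcal H}_\infty$-calculus}\label{S5}

We pass between discrete and continuous time in the usual way. If $W$ is an operator on $H$ with $\sup_m\|W^m\|\le M$, then
\[
(S_W(t)h)(r)=W^{\lfloor r+t\rfloor}h(r+t-\lfloor r+t\rfloor)
\]
defines a strongly continuous semigroup on $L^2((0,1);H)$. It is bounded by $M$, and $S_W(1)$ acts pointwise as $W$.
\medskip

\begin{proof}[Proof of Theorem \ref{main}]
For the first assertion we rescale time so that $t=1$, and we assume that $\|g\|_\infty\le1$. It suffices to consider $g$ which are square integrable on the imaginary axis. Indeed, $g_m(s)=g(s)m/(m-s)$ is such a function, $\|g_m\|_\infty\le1$, and $g_m(A)T(1)x\to g(A)T(1)x$ for $x\in D(A)$.

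The function $f(\xi)=e^{i\xi}g(i\xi)$ has its spectrum in $[1,\infty)$. Thus $f=\sum_{k\ge0}\Delta_kf$ in $L^2$, and by exponential stability
\[
g(A)T(1)=\sum_{k\ge0}(\Delta_kf)(A).
\]
Let $N=\lceil2\Lambda\rceil$, so that $\omega2^N\ge1$. With the sequence of Corollary \ref{upper}, choose $i$ such that $\ell_i\le N<\ell_{i+1}$. Then $2i\ge\log^*\Lambda-C$. We cover $\{0,\dots,N\}$ by at most $3N/\ell_i$ consecutive intervals of length $\ell_i$. Together they contribute at most $CN\rho^{2i}\le C\Lambda\rho^{\log^*\Lambda}$. By Lemma \ref{single}, the remaining terms contribute at most $C\sum_{k>N}e^{-c\omega2^k}\le C$. Since $\Lambda\rho^{\log^*\Lambda}\ge c$, the first assertion follows.

For the second assertion we take $W_N$ and $Q_N$ from Corollary \ref{lower} and put
\[
T(t)=e^{-t}\bigoplus_NS_{W_N}(2^Nt).
\]
For small $t$ let $N=\lfloor\log_2(1/t)\rfloor$ and
\[
g(s)=e^{-1}e^{-ts}\,Q_N\big(e^{2^{-N}(s+1)}\big).
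\]
Since $Q_N(0)=0$ and $t\le2^{-N}$, this function lies in $\Hi$. The maximum principle gives $|Q_N(z)|\le|z|^{2^N}$ for $|z|\ge1$, and so $\|g\|_\infty\le1$. On the $N$-th summand, $g(A)T(t)$ acts pointwise as $e^{-1}Q_N(W_N)$. The assertion follows, because $N$ is comparable to $\Lambda$ and $|\log^*N-\log^*\Lambda|\le C$.
\end{proof}

In \cite{Zw} and \cite{HR} the rate in $t$ is the same for all semigroups. We can describe all rates with this property.

\begin{corollary}\label{rates}
Let $b$ be a positive function on $(0,1)$, and put $\Lambda=1+\log(1/t)$. The following are equivalent.
\begin{enumerate}
\item For every exponentially stable semigroup on a Hilbert space and every $g\in\Hi$, we have $\|g(A)T(t)\|=O(b(t))$ as $t\downarrow0$.
\item For every $q\in(0,1)$, we have $\Lambda q^{\log^*\Lambda}=O(b(t))$ as $t\downarrow0$.
\end{enumerate}
\end{corollary}
\begin{proof}
The second statement implies the first by part 1 of Theorem \ref{main}, since a change of $\omega$ changes $\Lambda$ by a bounded amount. Conversely, suppose that $\Lambda q^{\log^*\Lambda}/b(t)\to\infty$ along a sequence $t_m\downarrow0$. Choose $M$ with $\rho=q$, and take the semigroup from part 2. The uniform boundedness principle, applied to the maps $g\mapsto g(A)T(t_m)/b(t_m)$, gives a single $g$ which violates the first statement.
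\end{proof}

For example, $\Lambda/(\log^*\Lambda)^k$ is a valid rate for every $k$. On the other hand, $\Lambda/\log\log\cdots\log\Lambda$ is not valid for any fixed number of logarithms.

We end with the discrete case. For a polynomial $p$ let $\|p\|_M$ be the supremum of $\|p(W)\|$ over all Hilbert space operators with $\sup_m\|W^m\|\le M$, and let $\|p\|_\infty$ be its supremum on the unit disc. Peller \cite{Pe} asked whether the norms $\|\cdot\|_M$, $M>1$, are all equivalent. The question is recorded as open in \cite{Pi1}, where it is noted that the result of Kalton and Le Merdy \cite{KL} settles the matrix-valued analogue.

\begin{corollary}
For $n\ge2$,
\[
c\,\rho^{\log^*n}\log n\le\sup\{\|p\|_M:\deg p\le n,\ \|p\|_\infty\le1\}\le C\rho^{\log^*n}\log n .
\]
Consequently, the norms $\|\cdot\|_M$, $M>1$, are pairwise inequivalent.
\end{corollary}
\begin{proof}
For large $n$ the lower bound is Corollary \ref{lower} with $N=\lfloor\log_2n\rfloor$. For the remaining $n$ take $p=1$.

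For the upper bound put
\[
T(t)=e^{-t/n}S_W(t),\qquad g(s)=e^{-s}\big(p(e^{s+1/n})-p(0)\big).
\]
Then $g\in\Hi$ with $\|g\|_\infty\le2e$, and $g(A)T(1)$ acts pointwise as $p(W)-p(0)I$. Now apply Theorem \ref{main} with $\omega=1/n$ and $t=1$.

Finally, $\rho$ is a strictly increasing function of $M$, and $\log^*n\to\infty$. Hence different values of $M$ give different orders of growth.
\end{proof}

\end{document}
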